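\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\hold}{\mathsf{hold}}
\newcommand{\acq}{\mathsf{acq}}
\newcommand{\Repair}{\mathsf{Repair}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\poly}{poly}

\title{Caching under Matroid Constraints:\\
Multi-Scale Sampling and Optimal Competitive Ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

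\begin{document}

\maketitle

\begin{abstract}
In matroid caching, the cached pages must form an independent set of a matroid of rank $k$. The model covers paging and, more generally, caches in which each page may occupy only some of the slots. We give a randomized $O(\log k)$-competitive algorithm for every matroid. This matches the lower bound for paging and closes the gap left by the $O(\log^2 k)$ bound of Buchbinder, Chen and Naor~\cite{BCN14}. Our method also gives an optimal $O(\log n)$-competitive algorithm for multistage matroid maintenance with unit acquisition costs, on a matroid with $n$ elements and rank $r$. The previous ratio was $O(\log n\log r)$~\cite{GTW14}.

The earlier algorithms lose one logarithm in computing a fractional solution and another in rounding it. We remove the second with an analysis that resembles one in the coreset construction of Huang, Li, Lu and Wu~\cite{HLLW}: the error of a random sample is bounded in total over geometric scales, and not at the worst scale. We maintain a random greedy basis and reweight the elements that an independent sample fails to span. The error at a scale is measured by the number of basis elements belonging to that scale, so a suitable distribution over scales makes it a small fraction of the progress.
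\end{abstract}

\tableofcontents
\newpage

\section{Introduction}
\label{sec:intro}

We study online caching when the content of the cache is subject to a matroid constraint. In classical paging, a cache holds any $k$ pages, requests arrive one at a time, and each requested page must be brought into the cache. In \emph{matroid caching}~\cite{BCN14}, the bound on the number of pages is replaced by independence in a matroid $M$ of rank $k$. On request $p_t$, the algorithm chooses an independent set $C_t\ni p_t$ without knowing the later requests. Starting from $C_0=\emptyset$, it pays the number of page loads,
\begin{equation}
\label{eq:cost}
\sum_{t\ge 1}|C_t\setminus C_{t-1}|.
\end{equation}

\paragraph{Matroid Constraints}
Matroids give a common description of several online problems in which a solution is expensive to change.
\begin{enumerate}
\item Paging~\cite{ST85}: This is matroid caching for a uniform matroid.
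\item Restricted caching~\cite{BETW01,FMS02,BCN14}: Each page has its own set of admissible slots, and pages may be moved between slots for free. This models set-associative, skewed-associative and companion caches. The feasible contents are the independent sets of a transversal matroid.
\item Multistage matroid maintenance~\cite{GTW14}: The algorithm holds a basis, for example a spanning tree, while the costs of the elements change. In each round it pays the current cost of its basis, plus an acquisition cost for every element it adds.
\end{enumerate}

\paragraph{Competitive Analysis}
A randomized algorithm is \emph{$\alpha$-competitive} if, on every input fixed in advance, its expected cost is at most $\alpha$ times the offline optimum. For paging, the best ratio (up to an additive constant in the cost) is the harmonic number $H_k=\Theta(\log k)$~\cite{FKLMSY91,MS91}. Logarithmic ratios for extensions of paging are often obtained in two steps: one first solves a fractional relaxation online, and then rounds it online with constant loss~\cite{BBN12}.

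\paragraph{Competitive Ratios under Matroid Constraints}
For matroids, the known rounding procedures lose more than a constant. Buchbinder, Chen and Naor~\cite{BCN14} obtained the ratio $O(\min\{d,\log k\}\cdot\log k)$ for matroid caching, where $d$ is the size of a largest circuit. In general this is $O(\log^2 k)$, whereas the best lower bound is $H_k$. To our knowledge, this gap has remained open since 2014, even for restricted caching.

The same gap appears in multistage maintenance. Gupta, Talwar and Wieder~\cite{GTW14} obtained the ratio $O(\log n\log r)$ for a matroid with $n$ elements and rank $r$. Under a standard complexity assumption, they showed that efficient algorithms cannot do better if the acquisition costs are non-uniform. This leaves open the basic case in which every change costs one. There the best lower bound is $\Omega(\log n)$.

\subsection{Our Contributions}

We close both gaps; see Table~\ref{tab:results}.

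\paragraph{Main Theorem}
Matroid caching is no harder than paging, up to a constant factor.

\begin{theorem}[\textbf{Informal; see Theorem~\ref{thm:caching}}]
\label{thm:intro_caching}
There is a randomized $O(\log k)$-competitive algorithm for caching under any matroid of rank $k\ge2$. It uses $\poly(k)$ expected time and independence queries per request.
\end{theorem}

\noindent
The ratio does not depend on the number of pages, and no additive constant is needed. It is optimal up to a constant factor by the lower bound for paging~\cite{FKLMSY91}. In particular, every restricted cache with $k$ slots admits an $O(\log k)$-competitive algorithm.

\begin{table}[t]
\centering
\small
\begin{tabular}{|c|c|c|c|}
\hline
Problem & Prior results & Our results & Lower bound\\ \hline
Matroid caching & $O(\log^2 k)$~\cite{BCN14} & $O(\log k)$ & $\Omega(\log k)$~\cite{FKLMSY91}\\ \hline
Restricted caching & $O(\log^2 k)$~\cite{BCN14} & $O(\log k)$ & $\Omega(\log k)$~\cite{FKLMSY91}\\ \hline
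Multistage maintenance & $O(\log n\log r)$~\cite{GTW14} & $O(\log n)$ & $\Omega(\log n)$~\cite{BLS92}\\ \hline
\end{tabular}
\caption{Randomized competitive ratios, in the worst case over matroids of the given rank or size. The last row is for unit acquisition costs.}
\label{tab:results}
\end{table}

\paragraph{Multistage Matroid Maintenance}
For the second problem, the logarithm multiplies only the acquisition cost of the offline solution.

\begin{theorem}[\textbf{Informal; see Theorem~\ref{thm:multistage}}]
\label{thm:intro_multistage}
For multistage matroid maintenance with unit acquisition costs and any $\eps\in(0,1]$, there is a randomized online algorithm whose expected cost is at most
\[
(1+\eps)\cdot\hold^\star+O\big(\eps^{-2}\log(n/\eps)\big)\cdot\acq^\star,
\]
where $\hold^\star$ and $\acq^\star$ are the holding cost and the acquisition cost of any offline solution.
\end{theorem}

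\noindent
We note two consequences.
\begin{itemize}
\item Taking $\eps=1$ gives the ratio $O(\log n)$. This is optimal already in rank one, which is the uniform metrical task system on $n$ states~\cite{BLS92}.
\item The theorem allows the set of available elements, and its rank, to vary. Thus a spanning forest of a fully dynamic graph on a vertex set $V$ can be maintained with at most $O(\log|V|)$ times the offline minimum number of changes, in expectation (Claim~\ref{claim:forest}).
\end{itemize}
Our results concern uniform loading and acquisition costs. For multistage maintenance, some such restriction is needed for efficient algorithms, by the hardness result of~\cite{GTW14}.

\subsection{Related Work}

Online restricted caching was studied by Brehob, Enbody, Torng and Wagner~\cite{BETW01}, and randomized algorithms for companion caches by Fiat, Mendel and Seiden~\cite{FMS02}. Unlike paging, the offline problem is NP-hard for such caches~\cite{BWTE04}. Chrobak et al.~\cite{CHLPRSY23} study a different extension, in which the request specifies the admissible slots.

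Guarantees that treat service and movement costs differently were studied by Blum and Burch~\cite{BB00} for experts, and by Buchbinder, Chen, Naor and Shamir~\cite{BCNS12} for fractional solutions under matroid constraints. Competitive recourse for dynamic covering and packing problems was developed by Bhattacharya, Buchbinder, Levin and Saranurak~\cite{BBLS23}. Rounding that preserves both marginals and distances is known as correlated sampling; see~\cite{AHM26,CC26} for recent work on uniform matroids. We do not round a prescribed fractional solution, and so we do not need a result of this kind.

Several of our ingredients are standard. Optimizing perturbed weights is the follow-the-perturbed-leader method~\cite{KV05}, and its analysis through the expected optimum is described in~\cite{ALST14}. Raising the weights of the elements that violate a random sample is Clarkson's reweighting technique~\cite{Cla95}. The span of a random sample in a matroid was analyzed by Karger~\cite{Kar98}. Keeping weights in a bounded range in order to follow a moving comparator is familiar from tracking experts~\cite{HW98}.

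\subsection{Technical Overview}
\label{sec:overview}

Our approach is related to two ideas that Huang, Li, Lu and Wu~\cite{HLLW} developed for coresets for constrained clustering. First, they measure the price of restoring a constraint by a transportation cost inside a matroid basis polytope. Second, they improve hierarchical sampling by giving up a uniform error bound for each geometric ring. The error of a ring depends on its \emph{level}, the number of centers that are relevant at that scale. One ring may have a large level, but the sum of the levels is small, and a non-uniform allocation of samples exploits this. We take the transportation viewpoint from the first idea, and our sum over scales resembles the second. We prove all the statements that we need.

\paragraph{Transport by Single Exchanges}
The pages left out of a maximal cache form a basis of the dual matroid, so a randomized algorithm transports a distribution over bases. The general bound of~\cite{HLLW} for such a transport is $n-1$ times the change in the marginals, because it follows augmenting paths. We use only moves that take a single exchange. Each element has a weight and an exponential clock whose rate is that weight, and we hold the greedy basis in the order of the clocks. Changing one weight causes at most one exchange. Its probability is bounded by the change in a potential $\Psi$.

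A request resets the weight of the requested page to the minimum. To keep that page out of the dual basis, we must then raise other weights. Raising a set $Q$ costs about $q(Q)$, the expected number of basis elements in $Q$. It makes progress towards the offline solution equal to the \emph{deficiency} of $Q$, the number of elements that every basis must take from $Q$. We therefore look for a set whose cost is comparable to its deficiency.

\paragraph{Summing Errors over Scales}
Run independent clocks until time $s$, and let $Q$ be the set of elements that are not yet spanned. Let $D(s)$ be its expected deficiency. We show that the expected cost exceeds $D(s)$ by at most the level of the scale $s$, which is the expected number of greedy elements per unit of $\ln s$. At a fixed scale, the level can be larger than $D(s)$ by a logarithmic factor. However, each greedy element belongs to one scale, so the levels of the scales beyond $s$ add up to exactly $D(s)$. If we choose the scale at random, with geometrically growing probabilities, the expected level becomes a small fraction of the expected deficiency (Lemma~\ref{lm:total_level}).

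Using many scales widens the range of the weights, but only by a polynomial factor. The competitive ratio is the logarithm of that range. In this way the two logarithms of the earlier algorithms are added instead of multiplied.

\section{Modeling and Definitions}
\label{sec:pre}

For a matroid $N$ on a finite set $E$, we write $\rk$ for its rank function and $\cl$ for its closure. A set $S$ \emph{spans} $A$ if $A\subseteq\cl(S)$. A \emph{basis of $A$} is a maximal independent subset of $A$. The restriction to $A$ is $N|A$, and the dual $N^*$ is the matroid whose bases are the complements of the bases of $N$. Given an order on $E$, the \emph{greedy basis} consists of the elements that are not spanned by their predecessors. It has maximum total key whenever the order is by decreasing key. For $x\in\R^E$ we write $x(S)=\sum_{v\in S}x_v$, and $\one_v$ is a unit vector.

Inputs are fixed in advance (the adversary is oblivious). Running times assume an independence oracle, exact real arithmetic, and exact sampling of uniform and exponential variables.

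\subsection{The Two Online Problems}

\begin{definition}[\textbf{Matroid caching}]
Let $M$ be a matroid of rank $k\ge1$ without loops. Its elements are called pages. After seeing the request $p_t$, the algorithm chooses an independent set $C_t\ni p_t$. The cost is given by~\eqref{eq:cost}, and $\OPT$ denotes its offline minimum.
\end{definition}

\begin{definition}[\textbf{Multistage matroid maintenance}]
\label{def:multistage}
Let $N$ be a matroid on a set $E$ of $n\ge2$ elements. In round $t$, the algorithm sees a set $A_t\subseteq E$ of available elements and costs $c_t:A_t\to\R_{\ge0}$. It then chooses a basis $B_t$ of $A_t$. With $A_0=B_0=\emptyset$, its cost is the sum of
\[
\hold=\sum_t c_t(B_t)\qquad\text{and}\qquad \acq=\sum_t|B_t\setminus B_{t-1}|.
\]
\end{definition}

\noindent
When every $A_t$ spans $E$, this is the problem of~\cite{GTW14} with unit acquisition costs. Elements of infinite cost are treated as unavailable.

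\subsection{Handling Restricted Caches and Spanning Forests}

The following two claims are direct applications of Theorems~\ref{thm:caching} and~\ref{thm:multistage}.

\begin{claim}[\textbf{Restricted caching}]
Restricted caching with $k\ge2$ slots and free rearrangement admits an $O(\log k)$-competitive algorithm.
\end{claim}

\begin{proof}
A set of pages fits in the cache if and only if it can be matched to admissible slots. These sets form a transversal matroid of rank at most $k$, so Theorem~\ref{thm:caching} applies.
\end{proof}

\begin{claim}[\textbf{Dynamic spanning forests}]
\label{claim:forest}
Consider an initially empty graph on a vertex set $V$, with $|V|\ge3$, under edge insertions and deletions. A spanning forest can be maintained online with an expected number of edge changes that is $O(\log|V|)$ times the offline minimum.
\end{claim}

\begin{proof}
Apply Theorem~\ref{thm:multistage} to the graphic matroid of the complete graph on $V$, with $A_t$ the current edge set and $c_t=0$. The number of edge changes of any solution lies between $\acq$ and $2\,\acq$.
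\end{proof}

\section{An Optimal Algorithm for Matroid Caching}
\label{sec:caching}

\begin{theorem}[\textbf{Matroid caching}]
\label{thm:caching}
For every matroid of rank $k\ge1$ and every request sequence, Algorithm~\ref{alg:cache} serves all requests with probability one, and its expected cost is $O(\log(2k))\cdot\OPT$. It takes $\poly(k)$ expected time per request.
\end{theorem}

\noindent
The algorithm and its analysis use the following notions. We define them for an arbitrary matroid $N$ on a set $E$ with $|E|\le n$, where $n\ge2$, and for a parameter $\delta\in(0,1/2]$. For caching, $\delta=1/2$ will suffice. Set
\begin{equation}
\label{eq:param}
\Lambda=\frac{n^2}{\delta},\qquad
\bar s=\frac{1}{2n\Lambda},\qquad
R=\delta\left\lceil\frac1\delta\Big(\ln\frac1{\bar s}+\frac1\delta\ln\frac{2n}{\delta}\Big)\right\rceil,\qquad
\kappa=\frac{(e^\delta-1)(1+\delta)}{\delta(1-\delta)}.
\end{equation}
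Note that $R=O(\delta^{-1}\log(n/\delta))$ and $R\ge2\ln(3n)$. Also $\kappa=1+O(\delta)$, and $\kappa<4$ for $\delta=1/2$.

The state of the algorithm is a vector $\theta\in\{0,\delta,2\delta,\dots,R\}^E$. The \emph{weight} of $v$ is $w_v=e^{\theta_v}$. We call $v$ \emph{heavy} if $w_v\ge\Lambda$, and \emph{saturated} if $\theta_v=R$.

\begin{definition}[\textbf{Clock basis and potential}]
\label{def:clock}
Let the \emph{seeds} $(\xi_v)_{v\in E}$ be independent exponential variables with mean one. For $\theta\in\R^E$, the \emph{clock} of $v$ is $T_v=\xi_v/w_v$, and its \emph{key} is $-\ln T_v=\theta_v-\ln\xi_v$. Let $B(\theta)$ be the greedy basis in order of increasing clocks. Define
\[
q_v(\theta)=\Pr[v\in B(\theta)]
\qquad\text{and}\qquad
\Psi(\theta)=\Exp\Big[\sum_{v\in B(\theta)}(\theta_v-\ln\xi_v)\Big].
\]
\end{definition}

\noindent
Both $q$ and $\Psi$ are deterministic functions of $\theta$. Since $B(\theta)$ maximizes the total key, $\Psi$ is nondecreasing in each coordinate. Ties between clocks have probability zero, and we ignore them.

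\begin{definition}[\textbf{Balanced seeds and settled states}]
The seeds are \emph{balanced} if $\xi_u<\Lambda\xi_v$ for all $u,v$. For $A\subseteq E$, the pair $(\theta,A)$ is \emph{settled} if $\theta$ vanishes outside $A$ and the heavy elements span $A$.
\end{definition}

\noindent
For $u\ne v$ we have $\Pr[\xi_u\ge\Lambda\xi_v]=1/(1+\Lambda)$. By a union bound, $n$ independent seeds satisfy
\begin{equation}
\label{eq:balanced}
\Pr[\text{the seeds are balanced}]\ge1-\delta.
\end{equation}

\subsection{Overview of the Proof of Theorem~\ref{thm:caching}}

We divide the requests into phases with $2k$ distinct pages, so that $n=2k$. Within a phase, the pages outside the cache form the clock basis of the dual matroid. The analysis is a chain of three comparisons. The expected number of exchanges is at most the total variation of $\Psi$ (Lemma~\ref{lm:transport}). The increase of $\Psi$ is at most $\kappa$ times the increase of $\theta$ on the pages missing from the optimal cache (Lemma~\ref{lm:repair}). Finally, $\theta$ is bounded by $R$, so the latter increase is at most $R$ for each load of the optimum and each page of the phase.

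These comparisons use independent seeds. The algorithm itself conditions the seeds on being balanced. This makes it feasible with probability one (Lemma~\ref{lm:settled}) and at most doubles its expected cost.

\subsection{The Caching Algorithm}

Weights are raised only by the procedure $\Repair$ in Algorithm~\ref{alg:repair}. It uses fresh randomness and never looks at the seeds. Its scale distribution is geometric: the probability of the ring $(x/2,x]$ is proportional to $x^\delta$, for $x\le\bar s$.

\begin{algorithm}[ht]
\caption{$\Repair(A)$}
\label{alg:repair}
\begin{algorithmic}[1]
\While{the heavy elements do not span $A$}
\State Draw a scale $s\in(0,\bar s]$ with $\Pr[s\le x]=(x/\bar s)^\delta$.
\State Form $Z\subseteq A$ by including each $v\in A$ independently with probability $1-e^{-w_vs}$.
\State Let $Q\gets A\setminus\cl(Z)$.
\State For each $v\in Q$ that is not saturated, set $\theta_v\gets\theta_v+\delta$.
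\EndWhile
\end{algorithmic}
\end{algorithm}

In Algorithm~\ref{alg:cache} we take $n=2k$ and $\delta=1/2$. The set $E$ consists of the pages requested so far in the current phase, and $N=(M|E)^*$. At the start of a phase, we set $E=\emptyset$ and draw $n$ seeds conditioned on being balanced, by rejection sampling. The first phase starts before the first request.

\begin{algorithm}[ht]
\caption{Serving a request $p$}
\label{alg:cache}
\begin{algorithmic}[1]
\State If $p\notin E$ and $|E|=2k$, start a new phase.
\State If $p\notin E$, add $p$ to $E$ with $\theta_p=0$, and give it the next unused seed.
\State Set $\theta_p\gets0$.
\State Run $\Repair(E\setminus\{p\})$ in the matroid $N=(M|E)^*$.
\State Change the cache to $E\setminus B(\theta)$.
\end{algorithmic}
\end{algorithm}

In terms of $M$, the cache is the greedy basis of $M|E$ in order of decreasing clocks. One iteration of $\Repair$ keeps $p$, keeps each other page $v$ with probability $e^{-w_vs}$, and raises the unsaturated pages other than $p$ that lie on a circuit of kept pages.

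\subsection{Proof of Theorem~\ref{thm:caching}: Performance Analysis of Algorithm~\ref{alg:cache}}

We use three lemmas, each valid for every matroid $N$ and every $\delta\in(0,1/2]$. The first gives feasibility.

\begin{lemma}[\textbf{Bases of settled states}]
\label{lm:settled}
If the seeds are balanced and $(\theta,A)$ is settled, then $B(\theta)\cap A$ is a basis of $A$, and each of its elements $v$ has $\theta_v>0$.
\end{lemma}

\begin{proof}
Let $x$ be the largest clock of a heavy element, or $0$ if there is none. If $u$ is heavy and $\theta_v=0$, then $T_u\le\xi_u/\Lambda<\xi_v=T_v$. Hence every element with clock at most $x$ has a positive coordinate, and so lies in $A$. These elements include all heavy ones, so they span $A$. The greedy algorithm picks a basis of $A$ from them, and picks no element of $A$ afterwards.
\end{proof}

\noindent
The second lemma relates the transportation cost to the potential. Here and in the third lemma, $q$, $\Psi$ and $B(\theta)$ refer to independent, unconditioned seeds.

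\begin{lemma}[\textbf{Transport under a change of one weight}]
\label{lm:transport}
Let $\theta\in\R^E$, $v\in E$, $a\ge0$ and $\theta'=\theta+a\one_v$. Then:
\begin{enumerate}
\item[(a)] $\Exp|B(\theta')\setminus B(\theta)|=\Exp|B(\theta)\setminus B(\theta')|\le\Psi(\theta')-\Psi(\theta)$.
\item[(b)] $(1-e^{-a})\,q_v(\theta')\le\Psi(\theta')-\Psi(\theta)\le(e^a-1)\,q_v(\theta)$.
\item[(c)] $q_u(\theta')\le q_u(\theta)$ for every $u\ne v$.
\end{enumerate}
Moreover, for $v\in A\subseteq E$, the probability $q_v(\theta)$ does not decrease if $N$ is replaced by $N|A$.
\end{lemma}

\noindent
We prove it in Section~\ref{sec:proof_transport}. The third lemma is the main one, and we prove it in Section~\ref{sec:proof_repair}.

\begin{lemma}[\textbf{Cost of a repair}]
\label{lm:repair}
Let $\theta$ be a state that vanishes outside $A$. Then $\Repair(A)$ stops after at most $4nR/\delta$ iterations in expectation, in a state $\theta'$ such that $(\theta',A)$ is settled. For every fixed set $S\subseteq A$ that spans $A$,
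\[
\Exp\big[\Psi(\theta')-\Psi(\theta)\big]\le\kappa\cdot\Exp\big[\theta'(S)-\theta(S)\big].
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:caching}]
\emph{Feasibility and running time.}
The set $E\setminus B(\theta)$ is a basis of $M|E$, so the cache is independent. Since $p$ is not a loop of $M$, the set $A=E\setminus\{p\}$ spans $N$. After the repair, Lemma~\ref{lm:settled} shows that $B(\theta)\cap A$ is a basis of $N$. Hence $p\notin B(\theta)$, and the request is served. The running time follows from Lemma~\ref{lm:repair} and~\eqref{eq:balanced}, because $|E|\le2k$ and ranks in $N$ can be computed from ranks in $M$.

\medskip\noindent
\emph{Setup for one phase.}
Fix an optimal offline solution. Consider a phase with $m\le2k$ distinct pages, during which this solution loads $\opt$ pages. We split the work of the algorithm into \emph{arrivals} of pages (Line~2) and changes of a single coordinate of $\theta$. Let $I$ be the total increase of $\Psi$ during repairs, and let $J$ be its total decrease in Line~3. Let $X$ be the number of elements that leave $B(\theta)$, summed over all single-coordinate changes.

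For now, let the seeds be unconditioned. The sequence of states is independent of the seeds. We may therefore condition on it and apply Lemma~\ref{lm:transport}(a) to each change, which gives
\begin{equation}
\label{eq:X}
\Exp X\le\Exp[I+J].
\end{equation}

\noindent
\emph{Bounding the increase.}
Let $C^\star$ be the current optimal cache and put $S=E\setminus C^\star$. On each request, let the optimum move first. Then $p\notin S$, and $S$ spans $N$ because $C^\star\cap E$ is independent in $M$. So Lemma~\ref{lm:repair} applies to $S$.

The quantity $\theta(S)$ starts at zero and ends at a value of at most $mR$. Lines~2 and~3 do not affect it, since $p\in C^\star$. It decreases only when the optimum loads a page, and then by at most $R$. Its total increase during repairs is therefore at most $R(m+\opt)$, and
\begin{equation}
\label{eq:I}
\Exp I\le\kappa R(m+\opt)\le4R(m+\opt).
\end{equation}

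\noindent
\emph{Bounding the decrease.}
A page belongs to $B(\theta)$ exactly when it is spanned in $M$ by the pages of $E$ with larger clocks. An arrival preserves this property, and it raises the rank of $N$ by at most one. So an arrival removes nothing from $B(\theta)$ and adds at most one element.

For a seed $\xi$ we have $\Exp\,e^{|\ln\xi|/2}\le\Exp[\xi^{1/2}+\xi^{-1/2}]=\tfrac32\sqrt\pi<3$. Jensen's inequality gives
\[
\Exp\max_v|\ln\xi_v|\le2\ln(3n)\le R.
\]
The largest absolute value of a key thus has expectation at most $2R$. It follows that each arrival changes $\Psi$ by at most $2R$, and that $\Psi\ge-2Rm$ at the end of the phase. As $\Psi=0$ at the start of the phase,
\begin{equation}
\label{eq:J}
J\le I+4Rm.
\end{equation}

\noindent
\emph{Counting loads.}
An arrival adds at most the new page to $E\setminus B(\theta)$. Hence the algorithm loads at most $m+X$ pages in the phase. Since $X\ge0$, conditioning on balanced seeds at most doubles its expectation, by~\eqref{eq:balanced}. Combining \eqref{eq:X}, \eqref{eq:I} and \eqref{eq:J}, the expected cost of the phase is at most
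\[
m+2\big(8R(m+\opt)+4Rm\big)\le25R\,(m+\opt).
\]

It remains to sum $m$ over the phases. If there is only one phase, then $m\le\OPT$ because the optimum starts with an empty cache. Otherwise, suppose there are $j+1\ge2$ phases. Each of the first $j$ has $2k$ distinct pages, so the optimum loads at least $k$ pages in each of them. The sum of $m$ is then at most $2k(j+1)\le4kj\le4\,\OPT$. In both cases the expected total cost is at most $125R\cdot\OPT$, and $R=O(\log(2k))$.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:transport}: Analysis of a Single Exchange}
\label{sec:proof_transport}

For an element $v$, let $\tau_v\in[0,\infty]$ be the first time $x\ge 0$ at which $\{u\ne v:T_u\le x\}$ spans $v$. It is independent of $T_v$ and does not depend on $\theta_v$. We have $v\in B(\theta)$ if and only if $T_v<\tau_v$, so
\begin{equation}
\label{eq:marginal}
q_v(\theta)=\Exp\big[1-e^{-w_v\tau_v}\big].
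\end{equation}
Raising another weight can only decrease $\tau_v$, and deleting other elements can only increase it. This proves (c) and the last assertion of the lemma.

Put $f(x)=q_v(\theta+x\one_v)$. For fixed seeds, the maximum total key is a piecewise linear function of $\theta_v$. Its slope is one when $v$ is in the basis, and zero otherwise. Taking expectations,
\begin{equation}
\label{eq:integral}
\Psi(\theta')-\Psi(\theta)=\int_0^af(x)\,dx.
\end{equation}
Since $0\le ye^{-y}\le1-e^{-y}$ for $y\ge0$, differentiating~\eqref{eq:marginal} gives $0\le f'\le f$. (The event $\tau_v=\infty$ contributes a constant to $f$.) Hence $e^{x-a}f(a)\le f(x)\le e^xf(0)$ for $x\in[0,a]$. Integrating proves (b).

We turn to (a). If $v$ is a loop or a coloop, the basis does not change. Otherwise, let $B^-$ and $B^+$ be the greedy bases of the deletion $N\setminus v$ and the contraction $N/v$. Neither depends on $\theta_v$, and the basis of maximum key is either $B^-$ or $B^+\cup\{v\}$. An element that is not spanned by its predecessors together with $v$ is not spanned by its predecessors alone. Thus $B^+\subseteq B^-$, and the two candidates differ by a single exchange. The exchange takes place exactly when $v$ enters the basis. By~\eqref{eq:integral}, this has probability
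\[
f(a)-f(0)=\int_0^af'(x)\,dx\le\int_0^af(x)\,dx=\Psi(\theta')-\Psi(\theta).
\]
This proves (a). \qed

\subsection{Proof of Lemma~\ref{lm:repair}: Error Analysis over Scales}
\label{sec:proof_repair}

Fix the state $\theta$ at the start of an iteration. We describe the sample through fresh independent exponential clocks $T_v$ of rate $w_v$, for $v\in A$. Let
\[
Z_x=\{v\in A:T_v\le x\}\qquad\text{and}\qquad Q_x=A\setminus\cl(Z_x).
\]
If the scale $s$ is drawn independently of these clocks, then $(Z_s,Q_s)$ has the same law as the pair $(Z,Q)$ in Algorithm~\ref{alg:repair}. Write $q_v=q_v(\theta)$.

\begin{definition}[\textbf{Deficiency and level of a scale}]
For $x\ge0$, define
\[
\pi_v(x)=\Pr[v\in Q_x],\qquad
D(x)=\Exp\big[\rk(A)-\rk(Z_x)\big],\qquad
L(x)=x\sum_{v\in A}w_v\pi_v(x).
\]
We call $D(x)$ the \emph{deficiency} and $L(x)$ the \emph{level} of the scale $x$.
\end{definition}

\noindent
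Let $B_A$ be the greedy basis of $N|A$ for the fresh clocks, and define $\tau_v$ in $N|A$ as in Section~\ref{sec:proof_transport}. Then $\pi_v(x)=e^{-w_vx}\Pr[\tau_v>x]$, and therefore
\begin{equation}
\label{eq:density}
\Pr[v\in B_A\text{ and }T_v>x]=\int_x^\infty w_ve^{-w_vy}\Pr[\tau_v>y]\,dy=\int_x^\infty w_v\pi_v(y)\,dy.
\end{equation}
Exactly $\rk(A)-\rk(Z_x)$ elements of $B_A$ have clocks larger than $x$. Summing~\eqref{eq:density} over $v$ gives
\begin{equation}
\label{eq:levels}
D(x)=\int_x^\infty L(y)\,\frac{dy}{y}.
\end{equation}

We first show that the error at one scale is at most its level.

\begin{lemma}[\textbf{Error analysis for one scale}]
\label{lm:one_scale}
For every $x>0$, we have $\Exp[q(Q_x)]\le D(x)+L(x)$.
\end{lemma}

\begin{proof}
Let $v\in A$. By Lemma~\ref{lm:transport}, $q_v\le\Pr[v\in B_A]$. Using~\eqref{eq:density} and $\pi_v\le1$,
\[
q_v\le\int_0^\infty w_v\pi_v(y)\,dy\le xw_v+\int_x^\infty w_v\pi_v(y)\,dy.
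\]
Multiply by $\pi_v(x)$, and bound this factor by one in the second term. Summing over $v$ and using~\eqref{eq:levels}, we obtain
\[
\Exp[q(Q_x)]=\sum_{v\in A}q_v\pi_v(x)\le L(x)+D(x).\qedhere
\]
\end{proof}

\noindent
We have no useful bound on $L(x)/D(x)$ at a prescribed scale. For example, in a direct sum of parallel classes of total weight one, this ratio equals $x$. Averaging over the scales gives the bound that we need.

\begin{lemma}[\textbf{Bounding the total level}]
\label{lm:total_level}
For the random scale $s$ of Algorithm~\ref{alg:repair}, we have $\Exp[L(s)]\le\delta\cdot\Exp[D(s)]$.
\end{lemma}

\begin{proof}
The density of $s$ at $y\in(0,\bar s]$ is $\delta(y/\bar s)^\delta/y$. By~\eqref{eq:levels} and Tonelli's theorem,
\[
\Exp[D(s)]=\int_0^\infty\Pr[s\le y]\,L(y)\,\frac{dy}{y}
\ge\int_0^{\bar s}\Big(\frac y{\bar s}\Big)^\delta L(y)\,\frac{dy}{y}
=\frac1\delta\,\Exp[L(s)].\qedhere
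\]
\end{proof}

\noindent
Saturated elements cannot be raised, so they make no progress. The last lemma shows that they are negligible. It determines our choice of $\bar s$ and $R$.

\begin{lemma}[\textbf{Progress of an iteration}]
\label{lm:progress}
Suppose that the heavy elements do not span $A$. Let $U$ be the set of saturated elements, and put $\bar D=\Exp[D(s)]$. Then $\bar D\ge1/2$ and $\Exp|Q_s\cap U|\le\delta\bar D$.
\end{lemma}

\begin{proof}
An element that is not heavy belongs to $Z_s$ with probability at most $\Lambda\bar s=1/(2n)$. Hence, with probability at least $1/2$, the set $Z_s$ contains only heavy elements. In that case $\rk(A)-\rk(Z_s)\ge1$, which proves the first bound.

If a saturated element $v$ lies in $Q_s$, then $s<T_v$. By Jensen's inequality and~\eqref{eq:param},
\[
\Pr[s<T_v]\le\Exp\big[(T_v/\bar s)^\delta\big]\le(e^R\bar s)^{-\delta}\le\frac\delta{2n}.
\]
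Thus $\Exp|Q_s\cap U|\le\delta/2\le\delta\bar D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:repair}]
Consider one iteration, and condition on the state at its start. Let $\Delta\Psi$ and $\Delta\theta(S)$ denote the changes during the iteration.

Raise the coordinates one at a time. By Lemma~\ref{lm:transport}(c), the probability $q_v$ does not increase before $v$ itself is raised. Lemma~\ref{lm:transport}(b) then gives $\Delta\Psi\le(e^\delta-1)\,q(Q)$. By Lemmas~\ref{lm:one_scale} and~\ref{lm:total_level},
\begin{equation}
\label{eq:cost_step}
\Exp[\Delta\Psi]\le(e^\delta-1)(1+\delta)\bar D.
\end{equation}

On the other hand, $S$ spans $A$ and $S\setminus Q\subseteq\cl(Z)$. Therefore
\[
|S\cap Q|\ge\rk(S)-\rk(S\setminus Q)\ge\rk(A)-\rk(Z).
\]
Every element of $(S\cap Q)\setminus U$ is raised by $\delta$. By Lemma~\ref{lm:progress},
\begin{equation}
\label{eq:gain_step}
\Exp[\Delta\theta(S)]\ge\delta(1-\delta)\bar D\ge\delta/4.
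\end{equation}

Together, \eqref{eq:cost_step} and~\eqref{eq:gain_step} give $\Exp[\Delta\Psi]\le\kappa\,\Exp[\Delta\theta(S)]$. All increments are nonnegative, so we may sum this inequality over the iterations. This proves the claimed bound on $\Psi$. Since $\theta(S)\le nR$ at all times, \eqref{eq:gain_step} with $S=A$ bounds the expected number of iterations by $4nR/\delta$. Finally, only elements of $A$ are raised, so the stopping condition says that $(\theta',A)$ is settled.
\end{proof}

\section{Multistage Matroid Maintenance}
\label{sec:multistage}

We now consider Definition~\ref{def:multistage}. The matroid $N$ is fixed, and we use the parameters~\eqref{eq:param} with $n=|E|$ and a small $\delta$.

\begin{theorem}[\textbf{Multistage maintenance}]
\label{thm:multistage}
For every $\eps\in(0,1]$, there is a randomized online algorithm with the following guarantee. For every input and every feasible solution $(B_t^\star)$, with costs $\hold^\star$ and $\acq^\star$,
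\[
\Exp[\hold+\acq]\le(1+\eps)\cdot\hold^\star+O\big(\eps^{-2}\log(n/\eps)\big)\cdot\acq^\star.
\]
Its expected running time is polynomial in $n$, $1/\eps$, the number of rounds, and $\sum_t c_t(A_t)$.
\end{theorem}

\subsection{The Maintenance Algorithm}

We first turn the costs into unit charges. Put $c_t(v)=0$ for $v\notin A_t$. Let round $t$ occupy the time interval $(t-1,t]$, during which each element $v$ accumulates cost at rate $c_t(v)$. Whenever the total accumulated by $v$ first reaches a positive integer, we issue a \emph{tick} on $v$. The ticks depend only on the input. Those of round $t$ are known when the round begins, and they concern only elements of $A_t$. Simultaneous ticks are put in a fixed order.

At the start, set $\theta=0$ and draw the seeds conditioned on being balanced. Each round is handled by Algorithm~\ref{alg:maintain}.

\begin{algorithm}[ht]
\caption{Round $t$}
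\label{alg:maintain}
\begin{algorithmic}[1]
\State Set $\theta_v\gets0$ for every $v\notin A_t$.
\State Run $\Repair(A_t)$ and record the set $B(\theta)\cap A_t$.
\For{each tick of round $t$, in order}
\State Let $v$ be the element of the tick, and set $\theta_v\gets\max\{0,\theta_v-\delta\}$.
\State Run $\Repair(A_t)$ and record the set $B(\theta)\cap A_t$.
\EndFor
\State Let $B_t$ be a set recorded in this round for which $c_t(B_t)$ is smallest.
\end{algorithmic}
\end{algorithm}

By Lemmas~\ref{lm:settled} and~\ref{lm:repair}, every set recorded in round $t$ is a basis of $A_t$. So the algorithm is feasible. The running time follows from Lemma~\ref{lm:repair}, since the number of ticks is at most $\sum_tc_t(A_t)$.

\subsection{Proof of Theorem~\ref{thm:multistage}: Performance Analysis of Algorithm~\ref{alg:maintain}}

Let $X$ be the number of elements that enter $B(\theta)$, summed over all single-coordinate changes. Let $H$ be the number of ticks whose element $v$ satisfies $\theta_v>0$ and $v\in B(\theta)$ just before the tick. Both quantities are defined for arbitrary seeds. We first bound the cost in terms of them.

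\begin{lemma}[\textbf{From costs to ticks and exchanges}]
\label{lm:ticks}
If the seeds are balanced, then $\hold+\acq\le H+2X+2\,\acq^\star$.
\end{lemma}

\begin{proof}
Consider the process that holds, at each moment, the most recently recorded set. It starts from the empty set. Let $a$ be its total number of acquisitions. The sets $B_t$ form a subsequence of the recorded sets, so $\acq\le a$. By the choice of $B_t$, the cost $\hold$ is at most the holding cost that this process accumulates in continuous time.

Suppose that $v$ accumulates cost $x$ during a maximal period in which the process holds it. At least $x-1$ ticks on $v$ occur strictly inside the period. Just before each of them, $v$ belongs to the current recorded set, so $\theta_v>0$ by Lemma~\ref{lm:settled}. These ticks are thus counted in $H$. There are $a$ such periods in total, and hence $\hold\le H+a$.

It remains to show that $a\le X+\acq^\star$. Let $B\cap A$ and $B'\cap A'$ be consecutive recorded sets, where $B$ and $B'$ are the corresponding clock bases. For the first record, take $A=\emptyset$ and $B=B(0)$. An acquired element lies either in $B'\setminus B$ or in $F=(B\setminus A)\cap A'$. Acquisitions of the first kind number at most $X$ in total.

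The set $F$ is empty if $A=A'$. Otherwise $A=A_{t-1}$ and $A'=A_t$ for some $t$. The set $F\cup(B\cap A)$ is independent, and $B\cap A$ is a basis of $A$. Since $B^\star_{t-1}\cup B^\star_t$ spans $A_{t-1}\cup A_t$, we get
\[
|F|\le\rk(A_{t-1}\cup A_t)-\rk(A_{t-1})\le|B^\star_t\setminus B^\star_{t-1}|.
\]
So acquisitions of the second kind number at most $\acq^\star$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multistage}]
First let the seeds be unconditioned. Let $I$ and $J$ be the total increase and the total decrease of $\Psi$. The initial state $\theta=0$ minimizes $\Psi$ over all states, so $J\le I$. The states are independent of the seeds. Lemma~\ref{lm:transport}(a) and the lower bound in Lemma~\ref{lm:transport}(b) therefore give
\begin{equation}
\label{eq:XH}
\Exp X\le\Exp[I+J]\le2\,\Exp I
\qquad\text{and}\qquad
\Exp H\le\frac{\Exp J}{1-e^{-\delta}}\le\frac{\Exp I}{1-e^{-\delta}}.
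\end{equation}

To bound $I$, we track $\theta(B^\star_t)$, and let the offline solution move at the beginning of each round. This quantity starts at zero. Line~1 does not affect it, because $B_t^\star\subseteq A_t$. It can decrease in two ways.
\begin{itemize}
\item Each element that leaves the offline solution decreases it by at most $R$. Each element held at the end contributes at most $R$ to its final value. These two kinds of elements number $\acq^\star$ in total.
\item Each tick in round $t$ on an element of $B^\star_t$ decreases it by at most $\delta$. A maximal period in which the offline solution holds an element at cost $x$ contains at most $x+1$ such ticks. So there are at most $\hold^\star+\acq^\star$ of them.
\end{itemize}
The total increase of $\theta(B^\star_t)$ during repairs is thus at most $\delta(\hold^\star+\acq^\star)+R\,\acq^\star$. Applying Lemma~\ref{lm:repair} with $S=B^\star_t$, we obtain
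\begin{equation}
\label{eq:I2}
\Exp I\le\kappa\delta\Big(\hold^\star+\big(1+R/\delta\big)\acq^\star\Big).
\end{equation}

Now condition on balanced seeds. By~\eqref{eq:balanced}, this multiplies the expectations of $H$ and $X$ by at most $1/(1-\delta)$. Lemma~\ref{lm:ticks}, \eqref{eq:XH} and \eqref{eq:I2} give
\[
\Exp[\hold+\acq]\le\frac{\kappa}{1-\delta}\Big(\frac{\delta}{1-e^{-\delta}}+4\delta\Big)\Big(\hold^\star+\big(1+R/\delta\big)\acq^\star\Big)+2\,\acq^\star.
\]
The factor in front is $1+O(\delta)$, and $R/\delta=O(\delta^{-2}\log(n/\delta))$. Taking $\delta$ to be a sufficiently small constant multiple of $\eps$ completes the proof.
\end{proof}

\end{document}
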